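\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tup}[1]{\langle #1\rangle}

\title{Forcing all patterns of projective uniformization}
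\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the possible patterns of the uniformization property in the projective hierarchy. Above the second level there are only the two classical constraints: $\Sigma^1_n$ and $\Pi^1_n$ do not both have the property, and $\Pi^1_n$-uniformization implies $\Sigma^1_{n+1}$-uniformization. Every constructible pattern which obeys them holds in a ccc extension of $L$. In particular, the alternating pattern given by projective determinacy is consistent relative to $\ZFC$ alone. At any of the $\Pi$-levels one can instead have $\Pi^1_n$-reduction together with a failure of boldface $\boldsymbol\Pi^1_n$-uniformization.
\end{abstract}

\section{Introduction}

Every relation between reals contains a function with the same domain. Lusin's uniformization problem is whether the function can be taken to be as simple as the relation.

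\begin{definition}
A \emph{uniformization} of $A\subseteq 2^\omega\times2^\omega$ is a function $f\subseteq A$ with the same domain as $A$. A pointclass $\Gamma$ has the \emph{uniformization property} if each relation in $\Gamma$ has a uniformization in $\Gamma$.
\end{definition}

Two weaker structural properties will also concern us.

\begin{definition}
$\Gamma$ has the \emph{reduction property} if for all $A_0,A_1\in\Gamma$ there are disjoint $B_i\subseteq A_i$ in $\Gamma$ with $B_0\cup B_1=A_0\cup A_1$. It has the \emph{separation property} if any two disjoint sets in $\Gamma$ are separated by a set which, together with its complement, lies in $\Gamma$.
\end{definition}

Pointclasses are lightface unless printed in bold. Lightface uniformization and reduction imply their boldface versions. Kond\^o's theorem gives uniformization for $\Pi^1_1$ and $\Sigma^1_2$. For the higher levels, two constraints are classical (see \cite{Mos}): $\Sigma^1_n$ and $\Pi^1_n$ cannot both have the uniformization property, and if $\Pi^1_n$ has it, then so does $\Sigma^1_{n+1}$. In $L$ the property lies on the $\Sigma$-side at all levels $n\geq2$ \cite{Addison}. Under projective determinacy ($\PD$) it holds for the classes $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$ \cite{Mos71}.

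Hoffelner has shown that much can be forced over $L$. He obtained $\Pi^1_3$-reduction without $\Pi^1_3$-uniformization \cite{Red}, and $\Pi^1_3$-uniformization \cite{Unif}. The main theorems of \cite{Mixed} add $\Sigma^1_n$-uniformization for all $n\geq4$ to each of these. In the first of them uniformization is shown to fail only in the lightface sense, and the boldface version is left open. The same paper asks for a model of both $\Pi^1_3$- and $\Pi^1_6$-uniformization, and for arbitrary patterns of $\Sigma$-uniformization. Recently he forced $\Pi^1_n$-uniformization over $L$ for any one fixed $n\geq3$ \cite[Theorem~B]{Global}, and remarked that a global version could involve at most every other level. In \cite{Sigma34} he separated $\boldsymbol\Sigma^1_3$- from $\Sigma^1_4$-uniformization. Kanovei and Lyubetsky \cite{KL}, following Harrington, made separation fail on both sides of one given level. We know of no earlier model, obtained without large cardinals, with $\Pi$-uniformization at two levels above the first.

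We show that all levels can be prescribed at once. A \emph{pattern} is a function
\[
\pi:\{3,4,5,\dots\}\to\{\Sigma,\Pi,\mathsf R,\mathsf N\}
\]
such that $\pi(n+1)=\Sigma$ whenever $\pi(n)\in\{\Pi,\mathsf R\}$.

\begin{theorem}\label{main}
Let $\pi\in L$ be a pattern. There is an extension of $L$ by a ccc forcing of size $\aleph_1$ in which the following hold for all $n\geq3$.
\begin{enumerate}
\item If $\pi(n)=\Sigma$, then $\Sigma^1_n$-uniformization holds.
\item If $\pi(n)=\Pi$, then $\Pi^1_n$-uniformization holds.
\item If $\pi(n)=\mathsf R$, then $\Pi^1_n$-reduction holds, and some $\Pi^1_n$ relation has no $\boldsymbol\Pi^1_n$ uniformization.
\item If $\pi(n)=\mathsf N$, then there are two disjoint $\Sigma^1_n$ sets, and two disjoint $\Pi^1_n$ sets, such that neither pair is separated by a $\boldsymbol\Delta^1_n$ set.
\end{enumerate}
\end{theorem}

In case (4), reduction and uniformization fail for both $\boldsymbol\Sigma^1_n$ and $\boldsymbol\Pi^1_n$. So the two classical constraints are the only ones.

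\begin{corollary}\label{classification}
Let $S,T\in L$ be sets of integers $\geq3$. The following are equivalent.
\begin{enumerate}
\item In some generic extension of $L$, for all $n\geq 3$, $\Sigma^1_n$-uniformization holds iff $n\in S$, and $\Pi^1_n$-uniformization holds iff $n\in T$.
\item $S\cap T=\emptyset$, and $n+1\in S$ for all $n\in T$.
\end{enumerate}
The same is true for boldface uniformization.
\end{corollary}

\begin{corollary}\label{pd}
If $\ZFC$ is consistent, then so is $\ZFC$ together with the statement that $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$ have the uniformization property for every $n$.
\end{corollary}

The pattern $(\Pi,\Sigma,\Sigma,\dots)$ gives the second main theorem of \cite{Mixed}. The pattern $(\mathsf R,\Sigma,\Sigma,\dots)$ gives the first, in the boldface form left open there. Corollary~\ref{classification} answers the two questions from \cite{Mixed} mentioned above. For a pattern $\pi\notin L$ the same proof works over $L[\pi]$, with $\pi$ as a parameter in all formulas, and gives the boldface statements.

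Several ideas are taken from Hoffelner's work. They are the transfinite thinning out of a class of continuations, with a product argument for its invariance \cite{Red,Unif}; the restarting of this process in phases, and diagonalization by withholding codes \cite{Mixed}; and the definition of higher coding predicates by alternating quantifiers over lower ones \cite{BPFA,Mixed,Global}. Our basic forcing is a variant of almost disjoint coding \cite{JS}. Amalgamation and existential closure are used as in model theory. The main new point is a treatment of a $\Pi$-level after which independent extensions can still be amalgamated. This allows the construction to be repeated at higher levels. No result of the papers just cited is used in the proof.

Sections~2 and~3 provide the coding at the third level. Section~4 sets up an induction on the projective levels. Section~5 treats the levels marked $\Sigma$ or $\mathsf N$, and Sections~6 and~7 those marked $\Pi$ or $\mathsf R$. Section~8 combines all levels, and Section~9 lists open questions.

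\section{Preliminaries}

Reals are elements of $2^\omega$, and integers are identified with fixed recursive reals. We code finite tuples of reals by reals $\tup{x_1,\dots,x_j}$, recursively and injectively. A $\Pi^1_n$ formula $U(z,y)$ is \emph{universal} if every $\Pi^1_n$ formula $\psi(x,y)$ is equivalent to $U(\tup{e,x},y)$ for some $e\in\omega$.

We recall three standard facts. A $\Pi^1_n$ uniformization of $U$ gives $\Pi^1_n$-uniformization. A $\Pi^1_n$ uniformization of $U\cap(2^\omega\times\{0,1\})$ gives $\Pi^1_n$-reduction. A $\Sigma^1_{n+1}$ uniformization of $U$ gives $\Sigma^1_{n+1}$-uniformization: choose a value together with a witness, and forget the witness.

Let $\CC=(2^{<\omega})^{<\omega}$, ordered by end-extension. In $L$ define $c_\alpha:\omega\to2^{<\omega}$ for $\alpha<\omega_1$ by recursion. Let $\delta_\alpha$ be the least $\delta>\alpha$ such that $L_\delta\models\ZFC^-$ and $(c_\beta:\beta<\alpha)\in L_\delta$. Let $c_\alpha$ be the $<_L$-least function which is $\CC$-generic over $L_{\delta_\alpha}$. The recursion is absolute to the levels of $L$ which satisfy $\ZFC^-$. Hence one $\Sigma^1_2$ formula defines $\{c_\alpha:\alpha<\omega_1\}$ in all extensions of $L$ which preserve $\omega_1$.

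\begin{lemma}\label{luzin}
If $\beta_1<\dots<\beta_j<\omega_1$ and $D\in L_{\delta_{\beta_1}}$ is a dense open subset of $\CC^j$, then $(c_{\beta_1},\dots,c_{\beta_j})$ extends an element of $D$.
\end{lemma}

\begin{proof}
The set of $\sigma\in\CC^{j-1}$ with $(c_{\beta_1}\res l,\sigma)\in D$ for some $l$ is dense and open, and it belongs to $L_{\delta_{\beta_2}}$. Use induction on $j$.
\end{proof}

\section{Coding machinery}

A \emph{label} is a real or one of two symbols $\mathsf c$, $\mathsf t$. For $\alpha<\omega_1$ and a real $u$ put
\[
X_{\alpha,u}=\{l\in\omega: c_\alpha(l)\subseteq u\},\qquad X_{\alpha,\mathsf c}=\emptyset,\qquad X_{\alpha,\mathsf t}=\omega .
\]
Let $\Phi_3(u)$ say that some infinite $r\subseteq\omega$ has finite intersection with every $X_{\alpha,u}$. This is a $\Sigma^1_3$ formula.

\begin{definition}
For a label $u$, the forcing $\QQ_u$ consists of the pairs $(s,F)\in2^{<\omega}\times[\omega_1]^{<\omega}$. We put $(s',F')\leq(s,F)$ if $s\subseteq s'$, $F\subseteq F'$, and $l\notin\bigcup_{\alpha\in F}X_{\alpha,u}$ whenever $l\geq|s|$ and $s'(l)=1$.
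\end{definition}

These forcings are $\sigma$-centered. $\QQ_{\mathsf c}$ adds a Cohen real and $\QQ_{\mathsf t}$ adds nothing. Let $u$ be a real and $F$ finite. By Lemma~\ref{luzin} there are infinitely many $l$ such that for all $\alpha\in F$, $c_\alpha(l)$ is the string of length one with entry $1-u(0)$. So the generic subset of $\omega$ added by $\QQ_u$ is infinite, and it witnesses $\Phi_3(u)$.

\begin{definition}
A \emph{coding iteration} is a finite support iteration of length less than $\omega_2$ whose $i$-th iterand is $\QQ_{\dot u_i}$ restricted below $\dot q_i$. Here $\dot u_i$ and $\dot q_i$ are $\PP_i$-names for a label and a condition. A condition $p$ is \emph{determined} if $p(i)$ is the check name of a pair $(s,F)$ for all $i\in\supp p$.
\end{definition}

\begin{lemma}\label{iterations}
\begin{enumerate}
\item A coding iteration is ccc, and its determined conditions form a dense set of size at most $\aleph_1$.
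\item Tails, restrictions below a condition, and two-step compositions of coding iterations are equivalent to coding iterations.
\item In a cardinal-preserving outer model, the names of a coding iteration define a coding iteration with the same determined conditions and the same order on them.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is standard. For compositions in (2), the ccc bounds the length of the second iteration below $\omega_2$, and we pad it with the label $\mathsf t$. The other cases are immediate. For (3), take all names to be built from determined conditions and use induction on the length. Membership and order at coordinate $i$ depend only on whether certain statements about finitely many bits of $\dot u_i$ and $\dot q_i$ are forced. For a fixed partial order this is absolute.
\end{proof}

\begin{lemma}\label{exact}
In an extension of $L$ by a coding iteration, a real $u$ satisfies $\Phi_3$ if and only if $u$ is one of the labels $u_i$.
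\end{lemma}

\begin{proof}
One direction was noted above. For the other, work in $L$. Suppose that $p$ forces that $\dot u$ is different from all $\dot u_i$ and that $\dot r$ witnesses $\Phi_3(\dot u)$. For each $\alpha<\omega_1$ choose a determined $p_\alpha\leq p$ and $m_\alpha\in\omega$ with
\[
p_\alpha\Vdash\dot r\cap X_{\alpha,\dot u}\subseteq m_\alpha .
\]
Write $p_\alpha(i)=(s_i^\alpha,F_i^\alpha)$ and $E_\alpha=\{\alpha\}\cup\bigcup_iF^\alpha_i$. Pass to an uncountable set $I$ of indices on which:
\begin{itemize}
\item $m_\alpha=m$ is constant, and the supports form a $\Delta$-system with root $a$;
\item the $E_\alpha$ form a $\Delta$-system with root $E$, and $E_\alpha\setminus E=\{\beta^\alpha_1<\dots<\beta^\alpha_j\}$ contains $\alpha$ and has constant size;
\item for $i\in a$, the string $s_i^\alpha=s_i$ and the sets $F_i^\alpha\cap E$ and $\{h:\beta_h^\alpha\in F_i^\alpha\}$ are constant.
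\end{itemize}
Put $\vec c^{\,\alpha}=(c_{\beta^\alpha_1},\dots,c_{\beta^\alpha_j})$. Let $D$ be the set of $\sigma\in\CC^j$ which are extended by $\vec c^{\,\alpha}$ for only countably many $\alpha\in I$. It is open. It is not dense, since otherwise Lemma~\ref{luzin} would make $I$ countable. So there is $\sigma$ with no extension in $D$. We may assume that all its coordinates have the same length $\ell\geq m$.

Pick $\alpha'\in I$ such that $\vec c^{\,\alpha'}$ extends $\sigma$. Choose a determined $q\leq p_{\alpha'}$ with $a\subseteq\supp q$, an $l\geq\ell$ and a string $w$ as follows. The condition $q$ forces $l\in\dot r$ and $w\subseteq\dot u$. For each $i\in a$ it either decides $\dot u_i$ to be one of the two symbols, or forces that $\dot u_i$ is a real with $w\not\subseteq\dot u_i$. Write $q(i)=(t_i,G_i)$, and let $\ell'$ exceed $l$ and all $|t_i|$. Extend $\sigma$ to $\sigma'$ by giving every coordinate the value $w$ on $[\ell,\ell')$. Pick $\alpha\in I$ such that $\vec c^{\,\alpha}$ extends $\sigma'$ and $\supp p_\alpha\cap\supp q=a$.

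Let $q'(i)=(t_i,G_i\cup F_i^\alpha)$ for $i\in a$, and let $q'$ agree with $q$ and with $p_\alpha$ on the rest of their supports. We show by induction on $i$ that $q'\res i$ is a condition below $q\res i$ and $p_\alpha\res i$. The only thing to check is this: if $i\in a$, $l'\geq|s_i|$, $t_i(l')=1$ and $\beta\in F_i^\alpha$, then $q\res i$ forces $l'\notin X_{\beta,\dot u_i}$.

Let $\beta'$ be the element of $F_i^{\alpha'}$ corresponding to $\beta$. As $q\leq p_{\alpha'}$, the condition $q\res i$ forces $l'\notin X_{\beta',\dot u_i}$. This settles the case that $\dot u_i$ is a symbol. It also settles the case that $\beta\in E$ or $l'<\ell$, since then $c_\beta(l')=c_{\beta'}(l')$. In the remaining case $c_\beta(l')=w$, and $q\res i$ forces $w\not\subseteq\dot u_i$.

Thus $q'\leq q,p_\alpha$. But $c_\alpha(l)=w$, so $q'$ forces $l\in\dot r\cap X_{\alpha,\dot u}$. As $l\geq m$, this is a contradiction.
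\end{proof}

\section{Worlds and structures}

\subsection{Worlds}

Fix a pattern $\pi\in L$. From now on $\omega_1$ and $\omega_2$ are those of $L$. To compare different generic extensions we work in $V=L[g]$, where $g$ is generic for $\operatorname{Col}(\omega,\omega_2)$.

A \emph{world} is a model $L[G]$, where $G\in V$ is generic over $L$ for a coding iteration. Worlds have the cardinals of $L$ and satisfy $\mathsf{GCH}$. When a world has to be treated as a set, we represent it by its $H(\omega_2)$. Write $W\sqsubseteq W'$ if $W'$ is an extension of $W$ by a coding iteration of $W$. This relation is transitive by Lemma~\ref{iterations}. Let $C_3(W)$ be the set of reals satisfying $\Phi_3$ in $W$. By Lemma~\ref{exact}, $C_3(W')$ consists of $C_3(W)$ and the real labels used between $W$ and $W'$.

For every coding iteration of a world, $V$ contains a generic filter through any given condition. Moreover, $V$ is a $\operatorname{Col}(\omega,\omega_2)$-generic extension of every world \cite[Chapter~26]{Jech}, and this forcing is homogeneous. So a statement $\varphi(W,a)$ with $a\in W$, evaluated in $V$, is equivalent to a statement about $a$ evaluated in $W$, uniformly in $W$. All notions below are definable in $V$ from $\pi$. We may therefore use them inside worlds, in definitions and in the forcing language.

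\begin{lemma}\label{copy}
Let $H\sqsubseteq W_1$ and $H\sqsubseteq W_2$. Let $a\in H$, $b\in W_2$, and suppose $\varphi(W_2,b,a)$. Then there are worlds $W_2'\sqsupseteq H$ and $W\sqsupseteq W_1,W_2'$ and some $b'\in W_2'$ such that $\varphi(W_2',b',a)$ holds and
\[
\R^{W_1}\cap\R^{W_2'}=\R^H,\qquad C_3(W)=C_3(W_1)\cup C_3(W_2').
\]
\end{lemma}

\begin{proof}
Write $W_2=H[G]$ and $b=\dot b^G$. Some $q\in G$ forces that the extension satisfies $\varphi$ with $\dot b$ and $a$. Take $G'\ni q$ generic over $W_1$, and put $W_2'=H[G']$, $b'=\dot b^{G'}$ and $W=W_1[G']$. Apply the product lemma and Lemma~\ref{iterations}(3).
\end{proof}

We call $b'$ a \emph{copy of $b$ over $H$}. The formula $\varphi$ will always be the conjunction of the properties of $b$ under discussion.

A \emph{chain} of length $\lambda$, where $0<\lambda\leq\omega_1$, is a sequence of objects $s_\xi\in W_\xi$ $(\xi<\lambda)$ in $\sqsubseteq$-increasing worlds, together with a world $W$, called its \emph{limit}. We require that the sequence belongs to $W$, that $W_\xi\sqsubseteq W$, and that $C_3(W)=\bigcup_\xi C_3(W_\xi)$. If $\lambda=\xi+1$ we require $W=W_\xi$, and if $\lambda=\omega_1$ we require $\R^W=\bigcup_\xi\R^{W_\xi}$.

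\begin{lemma}\label{chain}
Fix $s_0\in W_0$ and a rule for continuing chains, definable from parameters in $W_0$. Suppose that every chain of length less than $\omega_1$ which starts with $s_0$ and obeys the rule can be continued according to the rule, in a world $\sqsupseteq$ its limit. Then some chain of length $\omega_1$ starts with $s_0$ and obeys the rule.
\end{lemma}

\begin{proof}
In $W_0$ we build coding iterations $\PP_\lambda$, each an initial segment of the later ones, with names for chains of length $\lambda$ whose limit is the $\PP_\lambda$-extension. By hypothesis, $\PP_\lambda$ forces that some coding iteration, restricted below a condition, adds a next term. Choose names for both by the maximal principle, and append the iteration using Lemma~\ref{iterations}(2). At limits take direct limits. The requirement on $C_3$ follows from Lemma~\ref{exact}, and the one on reals from the ccc.
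\end{proof}

All chains below are built by this lemma. The rules consist of \emph{tasks} indexed by finite tuples of reals. Each world has $\aleph_1$ reals, so the usual bookkeeping treats every task at unboundedly many successor steps. When we \emph{pass to} an extension, it becomes the next term of the chain.

\subsection{The inductive hypothesis}

Let $K=\{2\}\cup\{n:\pi(n)\in\{\Sigma,\mathsf N\}\}$. Consecutive elements of $K$ differ by one or two. By induction on $k\in K$ we shall define a set of \emph{$k$-structures}, a preorder $\leq_k$ on it, and a $\Sigma^1_{k+1}$ formula $\Phi_{k+1}$.

A $k$-structure $M$ consists of a world $|M|$ and some data belonging to $|M|$. It includes a $j$-structure $M^{j}$ with the same world for each $j\leq k$ in $K$, where $M^k=M$. We write $\R(M)$ for the reals of $|M|$, and $C_{j+1}(M)$ for the set of those which satisfy $\Phi_{j+1}$ in $|M|$.

A family of at most $\aleph_1$ many $k$-structures is \emph{coherent} if for any two members $M,M'$ there is $M_0\leq_kM,M'$ with $\R(M_0)=\R(M)\cap\R(M')$. We shall verify the following.

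\begin{enumerate}
\item[(S1)] If $M\leq_kN$, then $|M|\sqsubseteq|N|$, $M^j\leq_jN^j$ for $j\leq k$ in $K$, and $\Sigma^1_k$ statements are absolute between $|M|$ and $|N|$.
\item[(S2)] Let $k>2$, and let $j$ be its predecessor in $K$. Let $N_0$ be a $j$-structure and $\F,D\in|N_0|$, where $D$ is a set of reals and $\F$ is a coherent family of $k$-structures. Suppose that $M^j\leq_jN_0$ for all $M\in\F$ and that $C_{j+1}(N_0)=\bigcup_{M\in\F}C_{j+1}(M)$. Then there is a $k$-structure $N$ above all members of $\F$ with
\[
N_0\leq_jN^j\qquad\text{and}\qquad C_{k+1}(N)=D\cup\bigcup_{M\in\F}C_{k+1}(M).
\]
\item[(S3)] Every increasing chain of $k$-structures of length $\omega_1$ has an upper bound whose world is the limit of the chain. We call it the \emph{union}.
\item[(S4)] The world of a $k$-structure satisfies the conclusions of Theorem~\ref{main} for all $n\leq k$.
\end{enumerate}

By (S1), $\Sigma^1_{k+1}$ statements persist upwards along $\leq_k$.

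The $2$-structures are the worlds, and $\leq_2$ is $\sqsubseteq$. Here (S1) is Shoenfield's theorem, and the other clauses are trivial.

\begin{lemma}\label{tools}
Assume (S1)--(S3) up to $k$. Write $\leq$ for $\leq_k$ and $C$ for $C_{k+1}$.
\begin{enumerate}
\item For each $k$-structure $M$ and each set of reals $D\in|M|$ there is $N\geq M$ with $C(N)=C(M)\cup D$ and $\R(N)\neq\R(M)$.
\item Every increasing chain $(M_\xi)$ has an upper bound $N$, in a world $\sqsupseteq$ its limit, with $C(N)=\bigcup_\xi C(M_\xi)$. For length $\omega_1$ the union is such a bound.
\item If $M_0\leq M_1,M_2$, then there are a copy $M_2'\geq M_0$ of $M_2$ over $M_0$ and some $N\geq M_1,M_2'$ with $\R(M_1)\cap\R(M_2')=\R(M_0)$ and $C(N)=C(M_1)\cup C(M_2')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a world containing a coherent family $\F$ and a set of reals $D$. Suppose $|M|\sqsubseteq W$ for $M\in\F$, and $C_3(W)=\bigcup_{M\in\F}C_3(M)$. We claim that $\F$ has an upper bound $N$ with $W\sqsubseteq|N|$, $\R(N)\neq\R^W$ and $C(N)=D\cup\bigcup_{M\in\F}C(M)$. For $k=2$, force over $W$ with $\QQ_{\mathsf c}$ and the $\QQ_u$ for $u\in D$. For $k>2$, apply the claim for the predecessor of $k$ with $D=\emptyset$, and then (S2).

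Now apply the claim to $\{M\}$, to the chain, and to $\{M_0,M_1,M_2'\}$ in the world given by Lemma~\ref{copy}. For the last sentence of (2), note that a witness to $\Phi_{k+1}(u)$ in the union lies in some $M_\xi$, and use (S1).
\end{proof}

In Sections~5--7 we fix $k\in K$, assume (S1)--(S4) up to $k$, and treat the next element of $K$. We keep the notation $\leq$ and $C$, and call the elements of $C(M)$ \emph{coded}. To \emph{code} a real is to apply Lemma~\ref{tools}(1), and to \emph{amalgamate} is to apply part (3).

\section{Forcing \texorpdfstring{$\Sigma$}{Sigma}-uniformization or a failure of separation}

Suppose that $n=k+1$ and $\pi(n)\in\{\Sigma,\mathsf N\}$. If $\pi(n)=\Sigma$, let $B(x,y)$ be a universal $\Pi^1_k$ formula. If $\pi(n)=\mathsf N$, let $B(x,y)$ say that $y\in\{0,1\}$. Put
\[
\Phi_{n+1}(u)\iff\exists a\,\neg\Phi_n(\tup{1,u,a}),
\]
and for $i<2$ put
\[
P_i=\{x:\Phi_n(\tup{0,x,i})\},\qquad P_i'=\{x:\neg\Phi_n(\tup{2,x,i})\}.
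\]
A $k$-structure is \emph{sound} if for each $x$ there is at most one $y$ such that $\tup{0,x,y}$ is coded, and this $y$ satisfies $B(x,y)$. A \emph{$Z$-extension} of $M$ is a sound $N\geq M$ with $C(N)\cap Z=\emptyset$. Let $Z(M)=\R(M)\setminus C(M)$.

\begin{definition}
An \emph{$n$-structure} is a sound $k$-structure $M$ with the following properties.
\begin{enumerate}
\item[(i)] A $\Sigma^1_n$ statement with parameters in $\R(M)$ which holds in some $Z(M)$-extension of $M$ holds in $|M|$.
\item[(ii)] If $\pi(n)=\Sigma$ and $\exists y\,B(x,y)$ holds in $|M|$, then some $\tup{0,x,y}$ is coded.
\item[(iii)] If $\pi(n)=\mathsf N$, then in $|M|$ the sets $P_0',P_1'$ are disjoint, and no $\boldsymbol\Delta^1_n$ set separates $P_0$ from $P_1$, or $P_0'$ from $P_1'$.
\end{enumerate}
For $n$-structures, $M\leq_nN$ means that $N$ is a $Z(M)$-extension of $M$.
\end{definition}

\begin{lemma}
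The $n$-structures satisfy (S1)--(S4).
\end{lemma}

\begin{proof}
(S1) follows from (i). For (S4), if $\pi(n)=\Sigma$ then $\Phi_n(\tup{0,x,y})$ defines a uniformization of $B$. If $\pi(n)=\mathsf N$, use soundness and (iii).

For (S3), let $N$ be the union of the $M_\xi$ as $k$-structures. It is a $Z(M_\xi)$-extension of each $M_\xi$, and so is every $Z(N)$-extension of $N$. Hence $N$ satisfies (i), and $\Sigma^1_n$ statements are absolute between $M_\xi$ and $N$. Clauses (ii) and (iii) follow, since every parameter lies in some $M_\xi$.

For (S2), let $\F,N_0,D$ be given. Let $M,M'\in\F$, and let $M_0$ witness their coherence. A real in $\R(M)\cap C(M')$ lies in $M_0$, so it is coded in $M_0$ and in $M$. If $\tup{0,x,y}\in C(M)$ and $\tup{0,x,y'}\in C(M')$, then $x\in\R(M_0)$, and by (S1) some $\tup{0,x,y_0}$ is coded in $M_0$. Thus $y=y_0=y'$. This shows that $N_0$ is a $Z(M)$-extension of every $M\in\F$.

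Extend $N_0$ to add a new real $a$ and no new codes, and put
\[
Z_0=\bigcup_{M\in\F}Z(M)\ \cup\ \{\tup{1,u,a}:u\in D\}.
\]
Starting here, we build an increasing chain of sound structures, together with a growing set $Z\supseteq Z_0$ of their reals, none of which is ever coded. No further tuple $\tup{1,u,a'}$ will enter $Z$. If $\pi(n)=\Sigma$, the set $Z$ stays equal to $Z_0$. If $\pi(n)=\mathsf N$, it never contains both $\tup{2,x,0}$ and $\tup{2,x,1}$; this is true of $Z_0$ by (iii). At limits we use Lemma~\ref{tools}(2). The tasks are as follows.

\begin{enumerate}
\item Given a $\Sigma^1_n$ statement, pass to a $Z$-extension satisfying it, if there is one.
\item Given $\tup{1,u,a'}\notin Z$, code it.
\item Let $\pi(n)=\Sigma$. If $B(x,y)$ holds and no $\tup{0,x,y'}$ is coded, code $\tup{0,x,y}$. This tuple is not in $Z$, by (ii) for the members of $\F$.
\item Let $\pi(n)=\mathsf N$. Given $x$, code one of $\tup{2,x,0},\tup{2,x,1}$ which is not in $Z$.
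\item Let $\pi(n)=\mathsf N$, and let $\sigma_0,\sigma_1$ be $\Sigma^1_n$ formulas with parameters. Add a new real $x$ and no new codes. Put $Z'=Z\cup\{\tup{0,x,0},\tup{0,x,1}\}$. If for some $i$ a $Z'$-extension satisfies $\sigma_i(x)$, pass to it and code $\tup{0,x,1-i}$. Otherwise replace $Z$ by $Z'$.
\item Let $\pi(n)=\mathsf N$, and let $\sigma_0,\sigma_1$ be as before. Add a new real $x$ and no new codes, and put into $Z$ all uncoded tuples $\tup{0,x',i}$ with $i<2$. If for some $i$ no $(Z\cup\{\tup{2,x,i}\})$-extension satisfies $\sigma_i(x)$, put $\tup{2,x,i}$ into $Z$ for one such $i$. Otherwise take such an extension for each $i$ and amalgamate the two. The result is sound, because neither of them codes a new $\tup{0,x',i}$ with $x'$ in their common part. So it is a $Z$-extension satisfying $\sigma_0(x)\wedge\sigma_1(x)$.
\end{enumerate}

Let $N$ be the union. It satisfies (i) because $Z\subseteq Z(N)$, and (ii) by task~3. Task~4 makes $P_0',P_1'$ disjoint. The real $x$ of task~5 either lies in $P_{1-i}$ and satisfies $\sigma_i$, or satisfies neither formula. The real $x$ of task~6 either lies in $P_i'$ and fails $\sigma_i$, or satisfies both formulas. So $\sigma_0,\sigma_1$ do not define complementary sets which separate either pair, and (iii) holds.

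Thus $N$ is an $n$-structure above $\F$. Its uncoded tuples $\tup{1,u,a'}$ are exactly those in $Z_0$. Hence $C_{n+1}(N)=D\cup\bigcup_{M\in\F}C_{n+1}(M)$.
\end{proof}

\section{Thinning out}

In this section and the next, $n=k+1$ and $\pi(n)\in\{\Pi,\mathsf R\}$. The next element of $K$ is then $n+1$.

Fix a universal $\Pi^1_n$ formula $U$. A \emph{request of type $e<4$} is a real $x=\tup{e,z}$. For such $x$, the $\Pi^1_n$ formula $A(x,y)$ says the following.
\begin{center}
\begin{tabular}{ll}
type 0: & $U(z,y)$, and in addition $y\in\{0,1\}$ if $\pi(n)=\mathsf R$;\\
type 1: & $y=\tup{y_0,a}$ for some $y_0,a$ with $U(z,y_0)$;\\
type 2: & $y=y$;\\
type 3: & $y=0$.
\end{tabular}
\end{center}

\subsection{Informal discussion}

We shall give some requests $x$ a value $v(x)$ with $A(x,v(x))$, and code all pairs $\tup{x,y}$ except the pairs $\tup{x,v(x)}$. Then $v$ is $\Pi^1_n$. Type~0 yields $\Pi^1_n$-uniformization or reduction, and type~1 yields $\Sigma^1_{n+1}$-uniformization. Type~2 carries the next coding predicate. Type~3 is used to defeat uniformization when $\pi(n)=\mathsf R$.

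A value may be chosen only when no permitted continuation can refute $A(x,v(x))$. Choosing values shrinks the class of continuations, so we proceed by transfinite recursion and stamp each value with the time of its choice. Ties cannot be broken by one fixed wellorder, since a $\boldsymbol\Delta^1_n$ wellorder excludes $\boldsymbol\Pi^1_n$-reduction \cite[Theorem~2.1]{PiSide}. We break them arbitrarily and record the choices.

An extension may contain new candidates for an old request. It must not assign one of them with an old stamp, as two such extensions could not be amalgamated. So the request has to wait, and meanwhile all its candidates may get coded. Condition (A2) below guarantees that an uncoded copy of a candidate can then still be added. The request receives it at one of certain widely spaced times, the epochs. The epochs are fixed ordinals, so independent extensions can use the same ones.

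\subsection{Allowable assignments}

Consider the triples $(M,v,e)$ in which $M$ is a $k$-structure and $v,e\in|M|$ are partial functions from $\R(M)$ to $\R(M)$ and to $\omega_2$, respectively. Let $\theta$ be the least regular cardinal of $V$ above the number of these triples. The \emph{epochs} are the ordinals $\theta\cdot\eta$ with $\eta<\omega_2$. A \emph{successor epoch} is one with $\eta$ a successor.

An \emph{assignment} $\fm$ of length $\lh(\fm)=\alpha<\theta\cdot\omega_2$ consists of $\alpha$, a $k$-structure $M$, and functions $v,t\in|M|$. Their common domain is a set of requests in $\R(M)$. The \emph{value} $v(x)$ is in $\R(M)$, and the \emph{stamp} $t(x)$ is less than $\alpha$. We write $\R(\fm)$ and $C(\fm)$ for $\R(M)$ and $C(M)$.

For $\beta\leq\alpha$, the assignment $\fm\res\beta$ has length $\beta$ and retains the values with stamps below $\beta$. For assignments of the same length, on $M$ and $N$, we write $\fm\preceq\fn$ if $M\leq N$ and the functions of $\fm$ are the restrictions to $\R(M)$ of those of $\fn$. In particular, a request of $\fm$ without a value has none in $\fn$.

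\begin{definition}\label{allowable}
The following notions are defined together, by recursion on the length.

A $\Pi^1_n$ statement with parameters in $\R(\fm)$ is \emph{secure} in $\fm$ if it holds in the world of every allowable $\fn\succeq\fm$. We call $y$ a \emph{true}, \emph{secure} or \emph{coded candidate} for $x$ if $A(x,y)$ is true, $A(x,y)$ is secure, or $\tup{x,y}$ is coded, respectively.

A request $x$ \emph{has a fresh candidate} in $\fm$ if there are allowable $\fh\preceq\fb\preceq\fm$ and $y\in\R(\fb)\setminus\R(\fh)$ such that
\begin{itemize}
\item $x\in\R(\fh)$, and $A(x,y)$ is secure in $\fb$;
\item every element of $C(\fb)$ lies in $\R(\fc)$ for some allowable $\fc\preceq\fb$ with $\tup{x,y}\notin\R(\fc)$.
\end{itemize}

An assignment $\fm$ is \emph{allowable} if the following hold for all $\beta<\lh(\fm)$.
\begin{enumerate}
\item[(A1)] If $t(x)=\beta$, then $\tup{x,v(x)}$ is not coded and $A(x,v(x))$ is secure in $\fm\res\beta$. Unless $\beta$ is an epoch, $A(x,v(x))$ is not secure in any $\fm\res\beta'$ with $\beta'<\beta$.
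\item[(A2)] If $x$ has type $0$, has no value in $\fm\res(\beta+1)$, and has a secure candidate in $\fm\res\beta$, then $x$ has a fresh candidate in $\fm\res\beta$.
\end{enumerate}
\end{definition}

The conditions at $\beta$ depend only on $\fm\res(\beta+1)$. So restrictions of allowable assignments are allowable. A statement secure in $\fm\res\beta$ is secure in $\fm$ and in every $\fn\succeq\fm$. In an allowable assignment secure statements are true. In particular, all values are true candidates.

\begin{lemma}\label{completion}
Let $\alpha<\theta\cdot\omega_2$.
\begin{enumerate}
\item Let $N$ be a $k$-structure. Let $\F\in|N|$ be a family of allowable assignments of lengths $\leq\alpha$ on structures $\leq N$, and let $v_0,t_0$ be the unions of their value and stamp functions. Assume:
\begin{enumerate}
\item $v_0,t_0$ are functions, and the functions of each $\fm\in\F$ are their restrictions to $\{x\in\R(\fm):t_0(x)<\lh(\fm)\}$;
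\item for each $\beta<\alpha$, every real of a member lies in a member of length $>\beta$;
\item every element of $C(N)$ lies in a member, and no $\tup{x,v_0(x)}$ is in $C(N)$.
\end{enumerate}
Then there is an allowable $\fn$ of length $\alpha$ on $N$, with $\fm\preceq\fn\res\lh(\fm)$ for all $\fm\in\F$, whose functions extend $v_0,t_0$. The additional values go only to requests of type $0$ lying in no member. If $\alpha>0$, we may also give the value $0$ to a prescribed request of type $3$ lying in no member.
\item If $\fm_0\preceq\fm_1,\fm_2$ are allowable of length $\alpha$, then there are a copy $\fm_2'$ of $\fm_2$ over $\fm_0$ and an allowable $\fn\succeq\fm_1,\fm_2'$ with
\[
\R(\fm_1)\cap\R(\fm_2')=\R(\fm_0),\qquad C(\fn)=C(\fm_1)\cup C(\fm_2').
\]
\item If $\fm\preceq\fn$ are allowable of length $\alpha$, then a statement with parameters in $\R(\fm)$ is secure in $\fm$ iff it is secure in $\fn$.
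\end{enumerate}
\end{lemma}

\begin{proof}
We prove the three parts together by induction on $\alpha$.

(1) Call a real \emph{new} if it lies in no member of $\F$. Start with $v_0,t_0$, and give the prescribed request, if there is one, the value $0$ and the stamp $0$. Then proceed in $|N|$ by recursion on $\beta<\alpha$. If a new request of type $0$ has no value yet and has a secure candidate in $\fn\res\beta$, give it such a candidate as its value, with stamp $\beta$. By (a), $\fm\res\beta\preceq\fn\res\beta$ whenever $\fm\in\F$ and $\beta\leq\lh(\fm)$.

Suppose that $\fn\res\beta$ is allowable. We check (A1) and (A2) at $\beta$. For a value coming from a member, (A1) follows from (c) and from part (3) at the lengths $\leq\beta$. If $x$ is new, then so is $\tup{x,v(x)}$, which is therefore not coded. The rest of (A1) holds by construction.

Let $x$ be as in (A2). Then $x$ is not new. Suppose first that some member $\fm$ of length $>\beta$ contains $x$ and a candidate for $x$ which is secure in $\fn\res\beta$. By part (3) this candidate is secure in $\fm\res\beta$. So $x$ has a fresh candidate in $\fm\res\beta$, and hence in $\fn\res\beta$.

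Otherwise, let $y$ be any secure candidate. Then $\tup{x,y}$ lies in no member of length $>\beta$. By (b) choose $\fm\in\F$ of length $>\beta$ containing $x$, and put $\fh=\fm\res\beta$ and $\fb=\fn\res\beta$. By (b) and (c), every coded real lies in some $\fm'\in\F$ of length $>\beta$, and $\fc=\fm'\res\beta$ is as required.

(2) Apply Lemma~\ref{tools}(3), copying the assignment along with its structure. Then apply (1) to $\{\fm_1,\fm_2'\}$. On common requests both assignments agree with $\fm_0$, which gives (a). If one of them codes a pair $\tup{x,v(x)}$ of the other, then $x\in\R(\fm_0)$. So the pair also violates (A1) in the assignment which codes it. This gives (c).

(3) One direction was noted above. If the statement is not secure in $\fm$, it fails in some allowable $\fm'\succeq\fm$. Amalgamate $\fn$ with a copy of $\fm'$ over $\fm$, by (2). The failure is $\Sigma^1_n$, so it persists to the amalgam.
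\end{proof}

Together with Lemma~\ref{tools}, part (1) gives two more operations on allowable assignments.

First, any real of $\fm$ which is not of the form $\tup{x,v(x)}$ can be coded in some allowable $\fn\succeq\fm$. We can also \emph{add a real}. By this we mean passing to an allowable $\fn\succeq\fm$ with more reals, the same codes, and no additional values for requests of nonzero type.

Second, take a chain of allowable assignments with nondecreasing lengths and with $\fm_\xi\preceq\fm_\zeta\res\lh(\fm_\xi)$ for $\xi<\zeta$. It has an allowable upper bound in the same sense, whose length is the supremum of the lengths. The bound has no additional codes, and no additional values for requests of nonzero type. For a chain of length $\omega_1$ it has no additional reals or values, and we again call it the \emph{union}. We use these bounds at all limit steps below.

\subsection{The fixed points}

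\begin{lemma}\label{stable}
Let $\fm$ be allowable, and let its length $\gamma$ be a successor epoch. Every request of type $0$ which has a secure candidate but no value in $\fm$ has a fresh candidate in $\fm$.
\end{lemma}

\begin{proof}
We first show that the stamps of an allowable assignment are determined by its structure, its values, and those stamps which are epochs. Suppose that $\fn,\fn'$ agree on these data but have different stamp functions $t,t'$. Let $\beta$ be the least stamp at which they differ, say $t(x)=\beta<t'(x)$. Then $\fn\res\beta=\fn'\res\beta$, and $t'(x)$ is not an epoch. By (A1), $A(x,v(x))$ is secure in $\fn\res\beta$ and not secure in $\fn'\res\beta$. This is absurd.

So fewer than $\theta$ triples $(M,v,t)$ occur in allowable assignments. For each triple, the lengths for which it is allowable form an interval. As $\gamma$ has cofinality $\theta$ in $V$, there is $\beta<\gamma$ such that the same triples are allowable for all lengths in $[\beta,\gamma)$. These triples are allowable for length $\gamma$ too. Conversely, if $\fn$ is allowable of length $\gamma$, then its restrictions to the lengths in $[\beta,\gamma)$ have all their stamps below $\beta$. Hence so has $\fn$, and its triple is allowable for length $\beta$.

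Thus security and freshness mean the same at lengths $\beta$ and $\gamma$. Now apply (A2) at $\beta$.
\end{proof}

\subsection{Passing an epoch}

\begin{definition}
Let $\fm$ be allowable, with an epoch as its length. It is \emph{clean} if no request of type $0$ without a value has a candidate which is both true and coded. It is \emph{ripe} if every request of type $0$ without a value which has a true coded candidate also has a secure uncoded one.
\end{definition}

\begin{lemma}\label{prolong}
Let $\fm$ be ripe of length $\gamma$, and let $\gamma'>\gamma$ be an epoch. Let $w$ be a function in the world of $\fm$ which gives secure uncoded candidates to some requests of types $1$ and $2$ without values. Then there is a clean $\fn$ of length $\gamma'$ with $\fn\res\gamma=\fm$ such that:
\begin{itemize}
\item the additional values for requests of nonzero type are exactly those given by $w$;
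\item every request of type $0$ with a secure candidate in $\fm$ has a value in $\fn$.
\end{itemize}
\end{lemma}

\begin{proof}
Assign the values from $w$ with stamp $\gamma$. At each $\beta\in[\gamma,\gamma')$, consider the requests of type $0$ which have no value yet and have an uncoded candidate that is secure in $\fn\res\beta$. Give each of them such a candidate, with stamp $\beta$.

By ripeness, the requests of type $0$ left without a value after step $\gamma$ have no true coded candidates. So at no step $\beta\geq\gamma$ is a request of type $0$ with a secure candidate left without a value. Hence (A2) is vacuous from $\gamma$ on, and $\fn$ is clean once it is allowable. For (A1), a value assigned at $\beta>\gamma$ was not secure earlier, since otherwise its request would already have received a value.
\end{proof}

The next notion is used only when $\pi(n)=\mathsf R$. If $\pi(n)=\Pi$, no real counts as spoiled.

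Let $d=\tup{z,a}\in\R(\fm)$. A real $b$ is an \emph{entry} of $d$ in $\fm$ if the request $\tup{3,\tup{d,b}}$ has a value. We call $d$ \emph{spoiled} in $\fm$ if one of the following holds:
\begin{itemize}
\item $U(z,\tup{d,b})$ is false for every entry $b$;
\item $U(z,\tup{d,b})$ is secure for two different entries $b$.
\end{itemize}
Along our extensions, false $\Pi^1_n$ statements stay false and secure ones stay secure. So adding a real preserves ripeness and cleanness. Neither adding a real nor Lemma~\ref{prolong} creates entries, so both keep spoiled reals spoiled.

\begin{lemma}\label{ripen}
Let $\fm\preceq\fm'$ be allowable, with a successor epoch as their length. There is a ripe $\fn\succeq\fm'$ such that every real spoiled in $\fm$ is spoiled in $\fn$.
\end{lemma}

\begin{proof}
In both cases we build a $\preceq$-increasing chain $(\fm_\xi)_{\xi<\omega_1}$ starting with $\fm'$, and let $\fn$ be its union.

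\emph{Case $\pi(n)=\Pi$.} Along the way we \emph{reserve} some pairs $\tup{x,y}$ for which $A(x,y)$ is secure. A pair is reserved only at the step at which it first appears. Call an allowable $\fc\preceq\fm_\xi$ \emph{safe} if it contains no reserved pair. A safe assignment then stays safe. We maintain:
\begin{equation}\tag{$*$}
\text{every coded real of $\fm_\xi$ lies in a safe $\fc\preceq\fm_\xi$.}
\end{equation}
This is true at the start. It is preserved at limits, where no codes are added.

A task is a coded pair $\tup{x,y}$ such that $x$ has type $0$ and no value. Take a safe $\fc$ containing it.

Suppose that $A(x,y)$ is not secure in $\fc$. Take an allowable $\fc'\succeq\fc$ in which it fails, and amalgamate $\fm_\xi$ with a copy of $\fc'$ over $\fc$. The copy meets $\R(\fm_\xi)$ in $\R(\fc)$, so it is safe. It contains all new codes, so $(*)$ persists.

Suppose that $A(x,y)$ is secure in $\fc$. By Lemma~\ref{stable}, $x$ has a fresh candidate in $\fc$, witnessed by $\fh\preceq\fb\preceq\fc$ and some $y'$. Amalgamate $\fm_\xi$ with a copy $(\fb',y'')$ of $(\fb,y')$ over $\fh$. Since $y''\notin\R(\fh)$, the pair $\tup{x,y''}$ is not in $\fm_\xi$, and we reserve it. No earlier reserved pair lies in $\fb'$, because
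\[
\R(\fb')\cap\R(\fm_\xi)=\R(\fh)\subseteq\R(\fc).
\]
By freshness, each coded real of $\fb'$ lies in some allowable $\fc''\preceq\fb'$ which omits $\tup{x,y''}$. This $\fc''$ is safe, so again $(*)$ persists.

The union also satisfies $(*)$, so no reserved pair is coded in $\fn$. Every task has been treated. Hence $\fn$ is ripe.

\emph{Case $\pi(n)=\mathsf R$.} There are two kinds of tasks. Given a $\Pi^1_n$ statement which is not secure, pass to an extension in which it fails. Given $d=\tup{z,a}\in\R(\fm)$ and an entry $b\notin\R(\fm)$ such that $U(z,\tup{d,b})$ is secure, amalgamate $\fm_\xi$ with a copy of itself over $\fm$. The copy of $b$ is a second entry with the same property.

Every true $\Pi^1_n$ statement is secure in $\fn$. A request of type $0$ has no fresh candidate, since $0$ and $1$ lie in every world. By Lemma~\ref{stable}, a request of type $0$ without a value therefore has no true candidate. So $\fn$ is ripe.

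Let $d=\tup{z,a}$ be spoiled in $\fm$. Suppose that it has an entry $b$ in $\fn$ for which $U(z,\tup{d,b})$ is true, and hence secure. If $b\in\R(\fm)$, then $b$ is an entry in $\fm$ and the statement is true there. So $d$ already has two entries with secure statements in $\fm$. If $b\notin\R(\fm)$, then by Lemma~\ref{completion}(3) the second task was carried out for $d$ and $b$. In both cases $d$ is spoiled in $\fn$.
\end{proof}

\section{Forcing \texorpdfstring{$\Pi$}{Pi}-uniformization or \texorpdfstring{$\Pi$}{Pi}-reduction}

For clean assignments write $\fm\trianglelefteq\fn$ if $\lh(\fm)\leq\lh(\fn)$, $\fm\preceq\fn\res\lh(\fm)$, and every real spoiled in $\fm$ is spoiled in $\fn$. This is a preorder. Requests of $\fm$ may now acquire new values in $\fn$.

The upper bound of a $\trianglelefteq$-increasing chain is clean and lies $\trianglelefteq$-above all terms. Indeed, its length is an epoch, and each of its codes and entries occurs in a term of the chain.

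\begin{lemma}\label{moves}
Let $\fm$ be clean, let $x\in\R(\fm)$ be a request, and let $y,z\in\R(\fm)$. Each of the following can be arranged in some $\fn\trianglerighteq\fm$.
\begin{enumerate}
\item[(a)] If $x$ has type $0$ or $1$: $A(x,y)$ is false, or $x$ has a value.
\item[(b)] $\tup{x,y}$ is coded, or $v(x)=y$.
\item[(c)] If $x$ has type $2$: $x$ has a value.
\item[(d)] If $\pi(n)=\mathsf R$: some $\tup{z,a}$ is spoiled and has an entry.
\end{enumerate}
Apart from $x$ in (c), no request of type $2$ in $\R(\fm)$ acquires a new value.
\end{lemma}

\begin{proof}
Use Lemma~\ref{prolong} with $w=\emptyset$ to obtain $\fm_0$ of length $\lh(\fm)+\theta$. Choose an allowable $\fm_1\succeq\fm_0$ as follows.

For (a), make $A(x,y)$ false if it is not secure in $\fm_0$. For (b), code $\tup{x,y}$ unless $v(x)=y$. For (d), first add a real $a$, and call the result $\fm_0$ again. Then $d=\tup{z,a}$ has no entries, so it is spoiled in $\fm_0$. Next add a real $b$, using the last clause of Lemma~\ref{completion}(1) to make $b$ an entry of $d$. In all other cases let $\fm_1=\fm_0$.

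Apply Lemma~\ref{ripen} to $\fm_0\preceq\fm_1$, and then add a real $a'$. The result is ripe, and no tuple involving $a'$ is coded. Finally apply Lemma~\ref{prolong} once more. In (a), if $x$ has type $1$ and no value and $y=\tup{y_0,a}$ is a secure candidate, take $w(x)=\tup{y_0,a'}$. In (c), if $x$ has no value, take $w(x)=a'$. Otherwise take $w=\emptyset$. In (a), a request of type $0$ with a secure candidate receives a value by the last clause of Lemma~\ref{prolong}.
\end{proof}

\begin{definition}
An \emph{$(n+1)$-structure} is a clean assignment $\fm$ with the following properties.
\begin{enumerate}
\item[(F1)] Every request of type $0$ or $1$ with a true candidate has a value. For every request $x$, each pair $\tup{x,y}$ is coded unless $v(x)=y$.
\item[(F2)] If $\fm\trianglelefteq\fn$ and no request of type $2$ in $\R(\fm)$ acquires a new value in $\fn$, then no request in $\R(\fm)$ does.
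\item[(F3)] If $\pi(n)=\mathsf R$, then for every $z$ some $\tup{z,a}$ is spoiled and has an entry.
\end{enumerate}
We put $\fm\leq_{n+1}\fn$ if $\fm\trianglelefteq\fn$ and no request in $\R(\fm)$ acquires a new value in $\fn$. Finally,
\[
\Phi_{n+2}(u)\iff\exists a\,\forall y\ \Phi_n\bigl(\tup{\tup{2,\tup{u,a}},y}\bigr).
\]
\end{definition}

\begin{lemma}
The $(n+1)$-structures satisfy (S1)--(S4).
\end{lemma}

\begin{proof}
By (F1) and (A1), in an $(n+1)$-structure we have, for all requests $x$,
\[
v(x)=y\iff\neg\Phi_n(\tup{x,y}).
\]
In particular, $\Phi_{n+2}(u)$ holds iff some request $\tup{2,\tup{u,a}}$ has no value.

\emph{(S4).} The relation $v(\tup{0,z})=y$ is $\Pi^1_n$. It uniformizes $U$ if $\pi(n)=\Pi$, and $U\cap(2^\omega\times\{0,1\})$ if $\pi(n)=\mathsf R$. The relation $\exists a\,(v(\tup{1,z})=\tup{y,a})$ is a $\Sigma^1_{n+1}$ uniformization of $U$.

Let $\pi(n)=\mathsf R$. The relation $E=\{(d,b):v(\tup{3,\tup{d,b}})=0\}$ is $\Pi^1_n$. Every $\boldsymbol\Pi^1_n$ relation has the form $f=\{(d,b):U(z,\tup{d,b})\}$ for some $z$. Take $d=\tup{z,a}$ as in (F3). The section $E_d$ is nonempty, and $f_d$ contains either none of its elements or at least two. So $f$ does not uniformize $E$.

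\emph{(S1).} Every $\Sigma^1_{n+1}$ statement has the form $\exists y\,U(z,y)$. It holds iff $\tup{1,z}$ has a value, and this does not change along $\leq_{n+1}$.

\emph{(S3).} Let $\fn$ be the union of a $\leq_{n+1}$-increasing chain $(\fm_\xi)$. It is clean, $\fm_\xi\trianglelefteq\fn$, and no request of $\fm_\xi$ acquires a new value in $\fn$. All its reals occur in the chain, so (F1) and (F3) are inherited. An extension of $\fn$ as in (F2) is also such an extension of every $\fm_\xi$, which gives (F2).

\emph{(S2).} Let $\F,N_0,D$ be given. Choose an epoch $\gamma$ above the lengths of all members, and prolong each member to length $\gamma$ by Lemma~\ref{prolong} with $w=\emptyset$. By (F1) this adds no values. By coherence, any two members have the same values and stamps on their common requests. As $C(N_0)=\bigcup_{\fm\in\F}C(\fm)$, it follows from (A1) that no pair $\tup{x,v(x)}$ of a member is coded in $N_0$. So Lemma~\ref{completion}(1) gives an allowable $\fn_0$ of length $\gamma$ on $N_0$. It is clean, because each of its codes comes from a member.

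We claim that $\fm\trianglelefteq\fn_0$ for $\fm\in\F$. Let $d=\tup{z,a}$ be spoiled in $\fm$. Suppose that it has an entry $b$ in $\fn_0$ with $U(z,\tup{d,b})$ true. Then the same holds in some $\fm'\in\F$. So the $\Sigma^1_{n+1}$ statement
\[
\exists b\,\bigl(E(d,b)\wedge U(z,\tup{d,b})\bigr)
\]
holds in $\fm'$. By coherence and (S1) it holds in $\fm$. Hence $d$ has two entries with secure statements in $\fm$, and it is spoiled in $\fn_0$. This proves the claim.

Add a real $a$ to $\fn_0$. Let $Z$ consist of the requests $\tup{2,\tup{u,a}}$ for $u\in D$, together with all requests of type $2$ which lie in a member of $\F$ and have no value there. No element of $Z$ has a value so far. Build a $\trianglelefteq$-increasing chain of length $\omega_1$ in which this remains true. The tasks are:
\begin{itemize}
\item all instances of Lemma~\ref{moves}(a), (b) and (d);
\item the instances of Lemma~\ref{moves}(c) with $x\notin Z$;
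\item for each request $x$: if some $\trianglelefteq$-extension gives a value to $x$ and to no element of $Z$, pass to it.
\end{itemize}
Let $\fn$ be the union. The first tasks give (F1) and (F3). By the second, the requests of type $2$ without a value in $\fn$ are exactly the elements of $Z$. An extension of $\fn$ as in (F2) gives no element of $Z$ a value. If it gives a value to some $x\in\R(\fn)$, it was available when the third task was treated for $x$, so $x$ has a value in $\fn$. Thus (F2) holds, and $\fn$ is an $(n+1)$-structure.

For $\fm\in\F$ we have $\fm\trianglelefteq\fn$, and no request of type $2$ in $\R(\fm)$ has acquired a value. By (F2) for $\fm$, we get $\fm\leq_{n+1}\fn$. Finally, the choice of $Z$ gives $C_{n+2}(\fn)=D\cup\bigcup_{\fm\in\F}C_{n+2}(\fm)$.
\end{proof}

This completes the induction on $k\in K$.

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
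Enumerate $K$ as $2=k_0<k_1<\cdots$. Write each countable ordinal as $\lambda+j$, where $\lambda$ is zero or a limit and $j\in\omega$. We build a chain $(M_\xi)_{\xi<\omega_1}$ in which $M_{\lambda+j}$ is a $k_j$-structure, and we call $k_j$ the \emph{height} of $\lambda+j$. We maintain two conditions.
\begin{enumerate}
\item[(i)] If $\xi<\zeta$ both have height at least $k\in K$, then $M_\xi^k\leq_kM_\zeta^k$.
\item[(ii)] $C_{k_j+1}(M_{\lambda+j})$ is the union of the sets $C_{k_j+1}(M_\xi)$ for $\xi<\lambda$ of height at least $k_j$.
\end{enumerate}
Let $M_0=L$. For limit $\lambda$, let $M_\lambda$ be the limit world of the chain built so far.

Given $M_{\lambda+j}$, put $k=k_{j+1}$ and
\[
\F=\{M_\xi^k:\xi<\lambda\text{ has height at least }k\}.
\]
This family is linearly ordered by $\leq_k$, so it is coherent. It is empty if $\lambda=0$, and otherwise its indices are cofinal in $\lambda$. By (i) and (ii), $C_{k_j+1}(M_{\lambda+j})=\bigcup_{M\in\F}C_{k_j+1}(M)$. So (S2) applies with $N_0=M_{\lambda+j}$ and $D=\emptyset$. Let $M_{\lambda+j+1}$ be the resulting $k$-structure. Conditions (i) and (ii) are preserved.

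By Lemma~\ref{chain} there is such a chain of length $\omega_1$. Let $W$ be its limit. For each $k\in K$, the structures $M_\xi^k$ with $\xi$ of height at least $k$ form a cofinal $\leq_k$-increasing chain with limit $W$. By (S3), $W$ is the world of a $k$-structure. By (S4), $W$ satisfies the conclusions of the theorem for all $n\leq k$. As $K$ is infinite, it satisfies them for all $n$.

Finally, $W$ is an extension of $L$ by a coding iteration, which is ccc and has a dense subset of size $\aleph_1$. Some condition forces the conclusions, and the restriction below it is the desired forcing.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{classification} and~\ref{pd}]
In Corollary~\ref{classification}, condition (2) is necessary by the classical constraints. If it holds, let $\pi$ be $\Sigma$ on $S$, $\Pi$ on $T$, and $\mathsf N$ elsewhere, and apply Theorem~\ref{main}. At the levels in $S\cup T$, uniformization holds on the prescribed side, both lightface and boldface, and hence fails on the other. At the remaining levels boldface separation fails on both sides. So do reduction and uniformization, boldface and hence lightface.

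For Corollary~\ref{pd}, let $T$ be the set of odd integers $\geq3$ and $S$ the set of even integers $\geq4$.
\end{proof}

\section{Open questions}

Corollary~\ref{classification} settles the patterns of uniformization, but not those of the weaker properties. For $\pi(n)=\Pi$ the requirement $\pi(n+1)=\Sigma$ is necessary. For $\pi(n)=\mathsf R$ it comes from our construction.

\begin{question}
Can $\Pi^1_n$-reduction and $\Pi^1_{n+1}$-reduction hold together? More generally, which patterns of reduction and separation are consistent?
\end{question}

The second question includes the problem from \cite{Mixed} of forcing separation on both sides of one level, which we do not address.

Under $\PD$ the alternating pattern comes from scales. We have not tried to produce scales here.

\begin{question}
Is it consistent relative to $\ZFC$ that every class $\Pi^1_{2n+1}$ has the scale property?
\end{question}

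\end{document}
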